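\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\xb}{\bar{x}}
\newcommand{\KK}{K^{O(1)}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newenvironment{Frame}[1]{\begin{mdframed}[frametitle={#1},frametitlerule=true]}{\end{mdframed}}

\title{Learning Most Two Layer Rectified Networks in Polynomial Time\\ without Gaussian Inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of recovering a two layer ReLU network from random labeled examples. For networks with one output and growing width, the known polynomial time algorithms need the inputs to be Gaussian, or need to be given the derivatives of the input density. We show that this requirement can be dropped for most networks and, assuming the hardness of Learning with Errors (LWE), cannot be dropped for all of them.

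Our algorithm is told nothing about the input distribution except numerical bounds. For every distribution there is an exceptional set of directions, of any prescribed inverse polynomial measure, such that for every polynomially conditioned network avoiding this set, the algorithm recovers in polynomial time each neuron whose hyperplane passes through the continuous part of the data. The width may be any polynomial in the dimension, the biases and signed output weights are arbitrary, and the labels may have mean zero noise. Without noise, a network all of whose neurons are of this kind is recovered exactly. As a consequence, networks with random hidden directions can be learned in fully polynomial time under every isotropic log-concave distribution, and under every bounded distribution perturbed by Gaussian noise of constant variance. In the other direction, we show that networks with linearly independent, polynomially conditioned weights and noisy labels become LWE-hard to learn when the Gaussian density is changed by a factor of $1\pm1/d$.
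\end{abstract}

\section{Introduction}

Neural networks are trained on data whose distribution is complicated and unknown, yet the theory of learning them efficiently is largely a theory of Gaussian inputs. For that distribution much is understood. Two layer networks with well-conditioned weights can be recovered in polynomial time \cite{GLM,BJW,ATV}, and networks with positive output weights can be learned with no conditioning assumption \cite{DDWZ,Zheng}.

These algorithms rest on integration by parts. Correlating the label with a Hermite polynomial produces a tensor whose rank one components are the hidden weights. For a general density $p$, the Hermite polynomial must be replaced by the score function $\nabla^\ell p/p$ \cite{JSA}, which in general cannot be estimated from polynomially many samples. It is therefore natural to ask whether efficient recovery is a property of the networks or an accident of the Gaussian.

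Let $f(t)=\max\{t,0\}$. We consider networks
\[
F(x)=\sum_{i=1}^k a_i f(\ip{w_i}{x}+b_i),\qquad w_i\in\R^d,\quad \|w_i\|=1,
\]
and call the $w_i$ the \emph{directions}. We are given independent examples $(x,y)$, where $x$ is drawn from an unknown distribution $\D$ and $\E[y\mid x]=F(x)$. Write $\xb=(x,1)$ and $v(w,b)=(w,b)/\sqrt{1+b^2}$. With $v_i=v(w_i,b_i)$ and $u_i=a_i\sqrt{1+b_i^2}/2$,
\begin{equation}\label{eq:abs}
F(x)=\sum_{i=1}^k u_i|\ip{v_i}{\xb}|+\ip{z_0}{\xb},\qquad z_0=\sum_i u_iv_i .
\end{equation}
To \emph{recover} a neuron is to find $u_i$ and $\pm v_i$. This determines the neuron up to an affine function.

We show that the Gaussian is needed only when the weights are aligned adversarially with the data. For a fixed distribution and most directions, a substitute for the score function can be computed from unlabeled inputs by linear algebra. For worst case directions, even a tiny change to the Gaussian density makes learning intractable.

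\subsection{Our Contributions}

Throughout, $R\ge1$ is a bound with $\E\|\xb\|^2\le R^2$, $|a_i|,|b_i|\le R$ and $\mathrm{Var}(y\mid x)\le R^2$. We use two conditions. The first is standard for Gaussian inputs \cite{ATV}.

\begin{definition}
A network is \emph{$(m,\kappa)$-conditioned} if $\|\sum_i\lambda_iv_i^{\otimes m}\|\ge\|\lambda\|/\kappa$ for all $\lambda\in\R^k$.
\end{definition}

For $m=1$ this is quantitative linear independence. Random networks of any polynomial width satisfy it with constant $m$ and polynomial $\kappa$ (Section \ref{sec:pred}).

The second condition asks that the data see the kink of a neuron. Something of this kind is necessary, since a neuron with all the data on one side of its hyperplane cannot be identified. Fix any lower semicontinuous $p\ge0$ with $\D(S)\ge\int_Sp$ for all Borel sets $S$, for instance a continuous density of $\D$. Put $p_r(x)=\min_{\|u\|\le r}p(x+u)$.

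\begin{definition}
For $r,\tau\in(0,1]$, the pair $(w,b)$ is \emph{$(r,\tau)$-visible} if $\int_{|\ip wx+b|\le r}p_{3r}(x)\,dx\ge\tau$.
\end{definition}

In words, a $\tau$ fraction of the data lies near the hyperplane and is spread out at scale $r$. Both parameters may be inverse polynomial. The rest of the distribution is arbitrary, and the algorithm does not know which examples belong to the good part.

\paragraph{Unknown Input Distributions.}
Let $\pi$ be any efficiently samplable distribution on the unit sphere, such as the uniform one. Let $\delta$ be a failure probability, and set $K=\max\{10,d+1,k,R,\kappa,1/r,1/\tau,1/\delta\}$.

\begin{theorem}\label{thm:main}
Fix $m\ge1$. There is an algorithm which, given the numerical parameters and a sampler for $\pi$, uses $\poly(K/\eps)$ examples and time and has the following guarantee. For every $\D$ with $\E\|\xb\|^2\le R^2$ there is a set $W$ of directions with $\pi(W)\ge1-\delta$ such that, for every $(m,\kappa)$-conditioned network with $w_1,\dots,w_k\in W$, with probability $1-\delta$ the algorithm outputs a list of pairs $(\hat u,\hat v)$ in which:
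\begin{enumerate}
\item each pair matches a different neuron $i$, meaning $|\hat u-u_i|\le\eps$ and $\min_\pm\|\hat v\pm v_i\|\le\eps$;
\item every $(r,\tau)$-visible neuron with $|a_i|\ge\tau$ is matched.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first polynomial time recovery algorithm for single output networks of polynomial width under an unknown nonparametric input distribution. Networks with several outputs can be handled one output at a time, with no rank assumption on the output layer. For standard Gaussian inputs the exceptional set disappears, because the learner can first apply a random rotation.

\paragraph{Exact Recovery.}
As in the Gaussian algorithm of Bakshi, Jayaram and Woodruff \cite{BJW}, approximate weights can be made exact when there is no noise.

\begin{theorem}\label{thm:exact}
In the setting of Theorem \ref{thm:main}, suppose that $y=F(x)$, and that every neuron is $(r,\tau)$-visible with $|a_i|\ge\tau$. Then $z_0$ and all the $u_i$ and $\pm v_i$ can be found exactly in time $\poly(K)$, with probability $1-2\delta$.
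\end{theorem}

\paragraph{Random Networks.}
For prediction we can remove both conditions on broad classes of distributions.

\begin{theorem}\label{thm:pred}
Fix constants $c\ge1$ and $\sigma_0>0$, and let $\gamma\in(0,1]$. Let $k\le d^c$, let the directions be independent and uniform, and let $|a_i|$, $|b_i|$ and $\mathrm{Var}(y\mid x)$ be at most $d^c$. The $a_i$ and $b_i$ may depend on $\D$ and on the directions. Let $\D_0,\D_1$ be arbitrary distributions on the ball $\|x\|\le\sqrt d$, and suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\D$ is isotropic and log-concave;
\item[(b)] $\D=(1-\gamma)\D_1+\gamma\,\big(\D_0*\cN(0,\sigma_0^2I)\big)$;
\item[(c)] $\D=\D_0*\cN(0,\gamma^2I)$, and each hyperplane is placed through an independent draw from $\D$.
\end{enumerate}
Then in time $\poly(d,1/\gamma,1/\eps)$ one can find, with probability $1-O(1/d)$, a network $\hat F$ with at most $k+2$ units and $\E_\D(\hat F-F)^2\le\eps$.
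\end{theorem}

The previous bound for random ReLU networks under such distributions was $d^{\poly(1/\eps)}$, for normalized output weights \cite{DSV}. For the logistic, tanh and softplus activations we obtain fully polynomial time under every bounded distribution with inverse polynomial smoothing (Theorem \ref{thm:smooth} in the appendix).

\paragraph{Worst Case Lower Bounds.}
The exceptional set in Theorem \ref{thm:main} cannot be removed.

\begin{theorem}\label{thm:hard}
Assume LWE (Assumption \ref{ass:lwe}). For infinitely many $d$ there is a family of pairs $(\D,F)$ such that:
\begin{enumerate}
\item the density of $\D$ is everywhere within a factor $1\pm1/d$ of the standard Gaussian density;
\item $F$ has $k\le d$ neurons, $|a_i|\le2$ and $|b_i|=O(\log d)$, and its directions are linearly independent with least singular value at least $d^{-12}$;
\item given labels $y=F(x)+\cN(0,1)$, no polynomial time algorithm succeeds with probability $1/2$ on every pair, either in finding a vector within $1/d$ of some $\pm w_i$, or in finding an efficiently computable $h$ with $\E_\D(h-F)^2\le d^{-3}$.
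\end{enumerate}
\end{theorem}

Under exactly Gaussian inputs, the same networks can be learned in polynomial time.

\paragraph{Limitations.}
Our exponents are not optimized, and they depend on $m$, $c$ and $\sigma_0$. Theorem \ref{thm:main} says nothing about purely discrete distributions. We also leave open part (c) of Theorem \ref{thm:pred} for arbitrary biases, where a hyperplane may pass through a gap in the data.

\subsection{Related Work}

\paragraph{Gaussian Inputs.}
Our starting point is \cite{BJW}, which gives exact and noisy recovery in polynomial time when both weight matrices have rank $k$. Awasthi, Tang and Vijayaraghavan \cite{ATV} handle one output, biases and polynomial width. Recently Diakonikolas, Diakonikolas, Wang and Zarifis \cite{DDWZ} and Zheng \cite{Zheng} gave fully polynomial algorithms for bias-free networks with positive output weights. The latter lists non-Gaussian inputs among the open directions.

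\paragraph{Other Inputs.}
Janzamin, Sedghi and Anandkumar \cite{JSA} assume that the score function is known. Gao, Makkuva, Oh and Viswanath \cite{GMOV} estimate it nonparametrically, which gives no polynomial bound in high dimension. Ge, Kuditipudi, Li and Wang \cite{GKLW} allow symmetric distributions, but need at least $k$ outputs. Kernel methods apply to all bounded distributions, in time exponential in the weight norms and $1/\eps$ \cite{GKKT}. Daniely, Srebro and Vardi \cite{DSV} study our order of quantifiers, in which the distribution is fixed and the weights are then drawn at random. Their approximation scheme covers every distribution on the sphere and every constant depth. It is not fully polynomial and does not recover weights.

\paragraph{Hardness.}
Daniely and Vardi \cite{DV} show that random networks are hard to learn if an arbitrary distribution may be chosen after the weights. Under Gaussian inputs, Song, Zadik and Bruna \cite{SZB} and Li, Zadik and Zampetakis \cite{LZZ} derive hardness from continuous LWE \cite{BRST}, using networks whose directions are all parallel. We start from the same periodic networks, and use the Gaussian lifting of LWE samples from \cite{GVV}.

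\paragraph{Balancing Weights.}
Estimating average derivatives by a weighted sum of labels is classical \cite{HS}, and choosing the weights to be accurate on a class of functions is the idea of minimax balancing \cite{HW}. We balance against random neurons instead of all of them. We also leave the functional being estimated unspecified, and prescribe only its rank one form.

\subsection{Our Techniques}

\paragraph{Ridge Preserving Filters.}
Given inputs $x^1,\dots,x^N$, we look for tensors $\alpha_1,\dots,\alpha_N$ such that $\frac1N\sum_j\alpha_j|\ip{v}{\xb^j}|$ is nearly a multiple of $v^{\otimes\ell}$. If this holds at the true neurons, then $\frac1N\sum_jy^j\alpha_j$ is nearly a combination of the $v_i^{\otimes\ell}$. The requirement is \emph{linear} in $\alpha$. We impose it on many simulated neurons, and it then holds for most others.

\paragraph{Finding a Filter with Signal.}
Many filters meet the requirement only because their response is almost zero. We therefore take the top generalized eigenvectors of two quadratic forms, which measure the response along $v^{\otimes\ell}$ and the response orthogonal to it. Integration by parts against a smooth function lying under $\D$ shows that good filters exist. A trace bound then shows that their responses are captured by a number of eigenvectors that does not grow with $N$. Increasing $N$ thus reduces the error and leaves the signal intact.

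\paragraph{Hiding a Nondegenerate Network.}
Perturbing the parallel directions of a periodic network makes them independent, but creates low frequency correlations that reveal the secret. We cancel these by a small \emph{high} frequency change in the input density, which beats against the periodic part of the network. The examples then differ from pure noise only at high frequencies, and can be simulated from LWE samples.

\subsection{Roadmap}
Section \ref{sec:exist} shows that filters exist, and Section \ref{sec:alg} computes them and proves Theorem \ref{thm:main}. Sections \ref{sec:exact}, \ref{sec:pred} and \ref{sec:hard} prove Theorems \ref{thm:exact}, \ref{thm:pred} and \ref{thm:hard}. The appendix treats smooth activations.

\subsection{Preliminaries}
Norms of vectors and tensors are Euclidean. We set $\ell=2m+1$ and $\mathcal T=(\R^{d+1})^{\otimes\ell}$. In Sections \ref{sec:exist}--\ref{sec:exact}, implied constants depend only on $m$; in particular, they never depend on $N$ or $\eps$. We say that $v(w,b)$ is visible if $(w,b)$ is $(r,\tau)$-visible. Algorithms work in the real RAM model, and we treat eigendecompositions as exact.

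The map $v\mapsto v^{\otimes m}$ is $m$-Lipschitz on the sphere. Hence in an $(m,\kappa)$-conditioned network, for $i\ne j$,
\begin{equation}\label{eq:sep}
\|v_i\pm v_j\|\ge\frac1{m\kappa},\qquad\sin\angle(v_i,v_j)\ge\frac1{2m\kappa}.
\end{equation}
If a vector valued function $E$ on $[-R,R]$ is bounded by $\Lambda$ and is $\Lambda$-Lipschitz, then for uniform $b$,
\begin{equation}\label{eq:interp}
\sup_b\|E(b)\|^3\le16R\Lambda\;\E_b\|E(b)\|^2 .
\end{equation}
Indeed, if the supremum of $\|E\|$ is $s$, then $\|E\|\ge s/2$ on an interval of length $s/(2\Lambda)$.

\section{Existence of Ridge Preserving Filters}\label{sec:exist}

The objects in this section are used only in the analysis. We first place a smooth function under $\D$.

\begin{lemma}\label{lem:q}
There is a smooth $q:\R^d\to[0,\infty)$, supported in $\|x\|\le\KK$, such that $q\le p$, all partial derivatives of $q$ of order at most $\ell$ are bounded pointwise by $\KK p$, and $\int_{\ip wx+b=0}q\ge\tau/4$ for every visible $(w,b)$.
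\end{lemma}
\begin{proof}
Let $\psi$ be the product of $d$ copies of a fixed smooth density, rescaled to have support in $[-r/\sqrt d,r/\sqrt d]$. It is supported in the ball of radius $r$, and its partial derivatives of order at most $\ell$ have $L^1$ norm $\KK$. Let $R'=R\sqrt{2/\tau}$ and $q=(p_r\mathbf 1_{\|x\|\le R'+2})*\psi$. The pointwise bounds follow because $p_r(x-u)\le p(x)$ for $\|u\|\le r$.

Let $x$ lie on the hyperplane, and let $|t|\le r$ and $\|u\|\le r$. The $r$-ball about $x-u$ lies in the $3r$-ball about $x+tw$. Therefore
\[
q(x)\ge p_{3r}(x+tw)\,\mathbf 1_{\|x+tw\|\le R'}.
\]
Integrate over $x$ and average over $t$. Since $\D(\|x\|>R')\le\tau/2$, the integral of $q$ over the hyperplane is at least $(\tau-\tau/2)/(2r)\ge\tau/4$.
\end{proof}

To treat the bias like the other coordinates we pass to $\R^{d+1}$. Fix a smooth density $\chi$ supported in $[1,2]$, and put $\Phi(z,s)=\chi(s)s^{-d}q(z/s)$. Under the substitution $Z=s\xb$ we have $dZ=s^d\,ds\,dx$, and so
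\begin{equation}\label{eq:lift}
\Phi(Z)\,dZ=\chi(s)q(x)\,ds\,dx.
\end{equation}
By the chain rule, the partial derivatives of $\Phi$ of order at most $\ell$ at $s\xb$ are bounded by $\KK s^{-d}p(x)$. In particular they have $L^1$ norm $\KK$.

For a function $G$ on $\R^{d+1}$ and a unit vector $v$, let $G_v(t)$ be the integral of $G$ over $\{\ip vZ=t\}$. For visible $v=v(w,b)$, equation \eqref{eq:lift} gives
\begin{equation}\label{eq:kink}
\Phi_v(0)=\sqrt{1+b^2}\int\frac{\chi(s)}s\,ds\int_{\ip wx+b=0}q\;\ge\;\tau/8 .
\end{equation}

\begin{lemma}\label{lem:ideal}
There are at most $K^\ell$ functions $A_J:\R^d\to\mathcal T$, each bounded by $\KK$, and scalars $c_J(v)$, such that for every unit $v$,
\[
\E\big[A_J(x)\,|\ip v\xb|\big]=c_J(v)\,v^{\otimes\ell},\qquad\E[A_J(x)\otimes\xb]=0 .
\]
If $v$ is visible, then $\sum_Jc_J(v)^2\ge\tau^2/16$.
\end{lemma}
\begin{proof}
For $J\in[d+1]^{\ell-2}$ let $Z^J=\prod_jZ_{J_j}$ and $\Phi^J=Z^J\Phi$. The function
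\[
G_J(x)=\int_1^2s^{d+1}\,\nabla^\ell\Phi^J(s\xb)\,ds
\]
is bounded by $\KK p(x)$. Since $p\,dx\le\D$, we can write $G_J\,dx=A_J\,d\D$ with $\|A_J\|\le\KK$.

Let $h(t)$ be $|t|$ or $t$, so that $h(st)=sh(t)$ for $s>0$. Then
\[
\E[A_J(x)h(\ip v\xb)]=\int\nabla^\ell\Phi^J(Z)\,h(\ip vZ)\,dZ=v^{\otimes\ell}\int(\Phi^J_v)^{(\ell)}(t)\,h(t)\,dt .
\]
The second equality holds because a derivative in a direction orthogonal to $v$ integrates to zero on each hyperplane $\ip vZ=t$. The last integral is $0$ for $h(t)=t$. For $h(t)=|t|$ it equals $c_J(v):=2(\Phi^J_v)^{(\ell-2)}(0)$.

Finally, $\sum_Jv^J\Phi^J_v(t)=t^{\ell-2}\Phi_v(t)$, so $\sum_Jv^Jc_J(v)=2(\ell-2)!\,\Phi_v(0)$. Since $\sum_J(v^J)^2=1$, the last claim follows from \eqref{eq:kink} and Cauchy--Schwarz.
\end{proof}

\section{A Polynomial Time Algorithm for Unknown Input Distributions}\label{sec:alg}

\subsection{Finding a Filter}

Fix inputs $x^1,\dots,x^N$. A \emph{filter} is an element $\alpha\in\mathcal T^N$, with norm given by $\|\alpha\|^2=\frac1N\sum_j\|\alpha_j\|^2$. Define
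\[
T_\alpha(v)=\frac1N\sum_j\alpha_j|\ip v{\xb^j}|,\qquad L_\alpha=\frac1N\sum_j\alpha_j\otimes\xb^j,
\]
\[
c_\alpha(v)=\ip{T_\alpha(v)}{v^{\otimes\ell}},\qquad e_\alpha(v)=T_\alpha(v)-c_\alpha(v)v^{\otimes\ell}.
\]
All four are linear in $\alpha$. Let $\bar\pi$ be the law of $v(w,b)$ for $w\sim\pi$ and independent $b$ uniform in $[-R,R]$. Our two quadratic forms are
\[
P(\alpha)=\E_{v\sim\bar\pi}\,c_\alpha(v)^2,\qquad
Q(\alpha)=\|\alpha\|^2+N\,\E_{v\sim\bar\pi}\|e_\alpha(v)\|^2+N\|L_\alpha\|^2 .
\]
Let $M=\lceil K^{C_1}\rceil$ for a sufficiently large constant $C_1$.

\begin{Frame}{Algorithm 1: FindFilter$(x^1,\dots,x^N)$}
\begin{enumerate}
\item Draw $N^4$ vectors from $\bar\pi$. Let $\hat P,\hat Q$ be $P,Q$ with expectations replaced by averages over these vectors.
\item Compute a basis $\alpha^1,\alpha^2,\dots$ of $\mathcal T^N$ that is orthonormal for $\hat Q$ and orthogonal for $\hat P$, with $\hat P(\alpha^1)\ge\hat P(\alpha^2)\ge\cdots$.
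\item Draw independent standard Gaussians $g_1,\dots,g_M$.
\end{enumerate}
\texttt{Output:} $\alpha=\sum_{j\le M}g_j\alpha^j$.
\end{Frame}

\begin{lemma}\label{lem:filter}
There is $\nu=K^{-O(1)}$ with the following property. For every $N\ge M$ there is a set $W$ with $\pi(W)\ge1-\delta$ such that, for each $w\in W$ and $|b|\le R$, the following hold for $v=v(w,b)$ with probability $1-K^{-3}$ over the inputs and Algorithm 1:
\begin{enumerate}
\item $\|\alpha\|\le\KK$, and $c_\alpha$ is bounded by $\KK$ and is $\KK$-Lipschitz on the sphere;
\item $\|e_\alpha(v)\|+\|L_\alpha\|\le\KK N^{-1/3}$;
\item if $v$ is visible, then $|c_\alpha(v)|\ge\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $w\sim\pi$ independently of everything else. By Markov's inequality, a nonnegative random variable is at most $K^6$ times its (conditional) mean, except with probability $K^{-6}$. Steps 1--3 use this at most ten times, and we assume that none of these bounds fails. The implied exponents in Steps 1 and 2 do not depend on $C_1$.

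\medskip\noindent\emph{Step 1: the empirical forms.}
We have $\hat R^2:=\frac1N\sum_j\|\xb^j\|^2\le\KK$. For any filter $\beta$, Cauchy--Schwarz shows that $T_\beta$ is bounded by $\hat R\|\beta\|$ and is Lipschitz with the same constant. So $c_\beta$ and $e_\beta$ are bounded and Lipschitz with constant $\KK\|\beta\|$, as functions of $v$ and hence of $b$.

For fixed $v$, the forms $c_\beta(v)^2$ and $\|e_\beta(v)\|^2$ in $\beta$ have operator norm at most $\hat R^2$, on a space of dimension $N(d+1)^\ell$. Their averages over $N^4$ draws are therefore within $\KK N^{-3/2}$ of their means in Frobenius norm. For large $C_1$ this gives
\[
P(\beta)\le\hat P(\beta)+\|\beta\|^2/N,\qquad Q(\beta)/2\le\hat Q(\beta)\le2Q(\beta)\qquad\text{for all }\beta.
\]
The form $\hat P$ is an average of rank one forms, so its trace is at most $\hat R^2$. Since $\hat Q(\beta)\ge\|\beta\|^2$, it follows that $\sum_j\hat P(\alpha^j)\le\hat R^2$. Hence
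\begin{equation}\label{eq:tail}
P(\beta)\le(\hat R^2/M+1/N)\,\hat Q(\beta)\qquad\text{for }\beta\in\mathrm{span}\{\alpha^j:j>M\}.
\end{equation}

\noindent\emph{Step 2: the signal.}
Consider the filters $\beta^J=(A_J(x^j))_{j\le N}$. The tensors $T_{\beta^J}(v)$ and $L_{\beta^J}$ are averages of $N$ independent terms with second moments $\KK$. By Lemma \ref{lem:ideal}, their means are $c_J(v)v^{\otimes\ell}$ and $0$. Therefore
\[
\sum_JQ(\beta^J)\le\KK,\qquad\sum_J\E_{v\sim\bar\pi}\big(c_{\beta^J}(v)-c_J(v)\big)^2\le\KK/N .
\]
Let $\tilde\beta^J$ be the $\hat Q$-orthogonal projection of $\beta^J$ onto the span of $\alpha^1,\dots,\alpha^M$. Let $\Delta(v)$ be the vector with entries $c_J(v)-c_{\tilde\beta^J}(v)$. Applying \eqref{eq:tail} to $\beta^J-\tilde\beta^J$ gives $\E_{v\sim\bar\pi}\|\Delta(v)\|^2\le\KK/M$. So for our $w$,
\[
\E_b\|\Delta(v(w,b))\|^2\le\KK/M .
\]
The function $\Delta$ is bounded and Lipschitz with constant $\KK$, because $A_J$ is bounded and $\|\tilde\beta^J\|^2\le\hat Q(\beta^J)$. By \eqref{eq:interp}, we can fix $C_1$ so that $\|\Delta(v(w,b))\|\le\tau/8$ for \emph{every} $|b|\le R$.

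Let $V(v)^2=\sum_{j\le M}c_{\alpha^j}(v)^2$. If $v=v(w,b)$ is visible, then Lemma \ref{lem:ideal} and Cauchy--Schwarz give
\[
\tau^2/64\le\sum_Jc_{\tilde\beta^J}(v)^2\le V(v)^2\sum_J\hat Q(\beta^J).
\]
Thus $V(v)\ge K^{-O(1)}$.

\medskip\noindent\emph{Step 3: the error.}
Now $C_1$ is fixed, and $Q(\alpha)\le2\hat Q(\alpha)=2\|g\|^2\le\KK$. This proves claim 1. It also bounds $\|L_\alpha\|^2$ and $\E_{v\sim\bar\pi}\|e_\alpha(v)\|^2$ by $\KK/N$. For our $w$ we then have $\E_b\|e_\alpha(v(w,b))\|^2\le\KK/N$, and \eqref{eq:interp} proves claim 2 for every $b$.

\medskip\noindent\emph{Step 4: the set $W$.}
The bounds above fail with total probability at most $K^{-5}$. Let $W$ consist of the $w$ for which the conditional failure probability is at most $K^{-4}$. Then $\pi(W)\ge1-1/K\ge1-\delta$. For fixed $v$, and given the basis, $c_\alpha(v)$ has law $\cN(0,V(v)^2)$. So $|c_\alpha(v)|\ge K^{-4}V(v)$ except with probability $K^{-4}$, which proves claim 3.
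\end{proof}

\subsection{Tensor Decomposition without a Gap}

Neurons that are not visible may contribute components of arbitrarily small weight. We therefore need a version of Jennrich's algorithm (see \cite{BCMV}) that finds the heavy components and assumes nothing about the light ones.

Let $B\ge\max\{K,20m\}$, and let $\eta=B^{-C_2}$ for a large constant $C_2$. For $S\in\mathcal T$ and $h\in(\R^{d+1})^{\otimes m}$, write $S(h)$ for the contraction of the first $m$ modes of $S$ with $h$.

\begin{Frame}{Algorithm 2: Decompose$(S,B)$}
Draw standard Gaussians $g,g'\in\R^{d+1}$. For each multiple $\theta$ of $\eta$ in $[0,2\pi]$:
\begin{enumerate}
\item Contract the last mode of $S$ with $g_\theta=g\cos\theta+g'\sin\theta$, obtaining a square matrix $\mathbf M_\theta$ of side $(d+1)^m$.
\item Maximize $\|S(h)\|$ over unit vectors $h$ in the span of the left singular vectors of $\mathbf M_\theta$ with singular value at most $\sqrt\eta$. Skip $\theta$ if this span is zero or if $\|S(h)\|<B^{-3}$.
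\item Let $\hat v$ be the top right singular vector of $S(h)$, viewed as a matrix with $d+1$ columns. Let $\hat\lambda=\ip{S(h)}{\hat v^{\otimes(m+1)}}/\ip h{\hat v^{\otimes m}}$.
\item Add $(\hat\lambda,\hat v)$ to the list, unless $\pm\hat v$ is within $B^{-2}$ of a vector already listed.
\end{enumerate}
\texttt{Output:} the list.
\end{Frame}

\begin{lemma}\label{lem:decomp}
Suppose the $v_i$ are $(m,\kappa)$-conditioned, $|\lambda_i|\le B$, and $\|S-\sum_i\lambda_iv_i^{\otimes\ell}\|\le\eta$. With probability $1-1/B$, each listed pair is within $B^{-3}$ of $\pm(\lambda_i,v_i)$ for a different $i$, and every $i$ with $|\lambda_i|\ge1/B$ occurs.
\end{lemma}
\begin{proof}
Let $\rho_i=(\ip g{v_i},\ip{g'}{v_i})$. The determinant of $(\rho_i,\rho_j)$ is $\sin\angle(v_i,v_j)$ times the determinant of a $2\times2$ standard Gaussian matrix, and the latter has density $e^{-|t|}/2$. By \eqref{eq:sep}, with probability $1-1/B$ all these determinants have magnitude at least $B^{-6}$, and $\|g\|^2+\|g'\|^2\le B^4$. Then for each $\theta$ at most one index has $|\ip{g_\theta}{v_i}|<B^{-9}$. Call this index special.

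Write $t_j=v_j^{\otimes m}$, and suppose that $\theta$ is not skipped. Then
\[
\Big\|\sum_j\lambda_j\ip{g_\theta}{v_j}\ip h{t_j}\,t_j\Big\|\le\sqrt\eta+B^2\eta .
\]
By conditioning, $|\lambda_j\ip h{t_j}|\le B^{O(1)}\sqrt\eta$ for each $j$ that is not special. Since $\|S(h)\|\ge B^{-3}$, a special index $i$ exists, and
\[
\big\|S(h)-\lambda_i\ip h{t_i}\,v_i^{\otimes(m+1)}\big\|\le B^{O(1)}\sqrt\eta .
\]
In particular $|\lambda_i\ip h{t_i}|\ge B^{-3}/2$ and $|\ip h{t_i}|\ge B^{-4}/2$. The perturbation bound for a rank one matrix now shows that $(\hat\lambda,\hat v)$ is within $B^{O(1)}\sqrt\eta\le B^{-3}$ of $\pm(\lambda_i,v_i)$. By \eqref{eq:sep}, Step 4 discards exactly the repeated indices.

Now let $|\lambda_i|\ge1/B$. Some grid angle has $|\ip{g_\theta}{v_i}|\le B^2\eta$, and $i$ is special for it. By conditioning, there is a unit $h_i$ orthogonal to every $t_j$ with $j\ne i$, such that $\ip{h_i}{t_i}\ge1/B$. Then $\|h_i^T\mathbf M_\theta\|\le B^{O(1)}\eta$, so $h_i$ is within $B^{O(1)}\sqrt\eta$ of the span in Step 2. Also $\|S(h_i)\|\ge B^{-2}-\eta$. Hence this angle is not skipped.
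\end{proof}

\subsection{Recovering the Weights}

\begin{Frame}{Algorithm 3: RecoverNeurons}
\begin{enumerate}
\item Set $B=(K/\eps)^{C_3}$ and draw $N=\lceil B^{C_4}\rceil$ examples, for large constants $C_3,C_4$.
\item Compute $\alpha=\text{FindFilter}(x^1,\dots,x^N)$ and $S=\frac1N\sum_jy^j\alpha_j$.
\item Run Decompose$(S,B)$, and keep the pairs $(\hat\lambda,\hat v)$ with $|c_\alpha(\hat v)|\ge\nu/2$.
\end{enumerate}
\texttt{Output:} the pairs $(\hat\lambda/c_\alpha(\hat v),\,\hat v)$.
\end{Frame}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $\eps\le1$, and take $W$ from Lemma \ref{lem:filter}. With probability $1-K^{-2}$, its conclusions hold for all $k$ neurons. Put $\lambda_i=u_ic_\alpha(v_i)$. By \eqref{eq:abs},
\[
S-\sum_i\lambda_iv_i^{\otimes\ell}=\sum_iu_ie_\alpha(v_i)+L_\alpha z_0+\frac1N\sum_j\big(y^j-F(x^j)\big)\alpha_j .
\]
The filter does not depend on the labels, so the last term has conditional second moment at most $R^2\|\alpha\|^2/N$. Except with further probability $K^{-2}$, the right side therefore has norm at most $\KK N^{-1/3}\le\eta$.

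All $|\lambda_i|$ are at most $\KK\le B$. A visible neuron with $|a_i|\ge\tau$ has $|\lambda_i|\ge\tau\nu/2\ge1/B$. So Lemma \ref{lem:decomp} applies and lists every such neuron. The function $c_\alpha$ is odd, because $\ell$ is odd, and it is $\KK$-Lipschitz. Hence these neurons survive Step 3.

For any surviving pair, $(\hat\lambda,c_\alpha(\hat v))$ is within $\KK B^{-3}$ of $\pm(u_ic_\alpha(v_i),c_\alpha(v_i))$. As $|c_\alpha(\hat v)|\ge\nu/2$, the ratio is within $\eps$ of $u_i$. The total failure probability is at most $2K^{-2}+1/B\le\delta$, and each step takes time polynomial in $N$.
\end{proof}

\section{An Exact Algorithm for Noiseless Labels}\label{sec:exact}

Following \cite{BJW}, we use approximate weights to determine activation patterns and then solve a linear system. The work is in proving uniqueness for a general distribution.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
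Run Algorithm 3 with $\eps=K^{-O(1)}$ to be chosen. Changing the sign of $v_i$ does not affect $|\ip{v_i}\xb|$, so we may assume $\|\hat v_i-v_i\|\le\eps$ for all $i$. On the cone
\[
\mathcal G=\{Z:|\ip{\hat v_i}Z|>\eps\|Z\|\text{ for all }i\},
\]
the signs of $\ip{\hat v_i}Z$ and $\ip{v_i}Z$ agree. For $\mathbf z=(\mathbf z_0,\dots,\mathbf z_k)$ with $\mathbf z_i\in\R^{d+1}$, let
\[
H_{\mathbf z}(Z)=\ip{\mathbf z_0}Z+\sum_{i\ge1}\mathrm{sign}(\ip{v_i}Z)\ip{\mathbf z_i}Z .
\]
Each fresh example with $\xb\in\mathcal G$ gives a known linear equation $H_{\mathbf z}(\xb)=y$. These equations are solved by $\mathbf z_0=z_0$ and $\mathbf z_i=u_iv_i$. Together with $\hat v_i$, this solution determines $u_i$ and $v_i$.

We claim that every $\mathbf z\ne0$ satisfies
\begin{equation}\label{eq:unique}
\Pr[\xb\in\mathcal G,\ H_{\mathbf z}(\xb)\ne0]\ge K^{-O(1)}.
\end{equation}
Given this, as long as the solution is not unique, each new example lowers the dimension of the solution space with probability $K^{-O(1)}$. So $\KK$ examples suffice with probability $1-\delta$.

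To prove \eqref{eq:unique}, choose $i\ge1$ with $\mathbf z_i\ne0$, or $i=1$ if there is none. Let $Z'$ be the reflection of $Z$ in $v_i^\perp$. For $h>0$ let
\[
E=\{Z:h/2<\ip{v_i}Z\le h,\ \ |\ip{v_j}Z|>3h\text{ for all }j\ne i\}.
\]
For $Z\in E$, the sign patterns of $Z$ and $Z'$ differ only at $i$. The linear functions representing $H_{\mathbf z}$ at these two points differ by $2\mathbf z_i$, and they are not both zero. So for almost every $Z\in E$, the function $H_{\mathbf z}$ is nonzero at $Z$ or at $Z'$.

The second derivatives of $\Phi$ have $L^1$ norm $\KK$. Hence all two dimensional marginals of $\Phi$, and all integrals of $\|\nabla\Phi\|$ over hyperplanes, are at most $\KK$. With \eqref{eq:kink} and \eqref{eq:sep}, this gives
\[
\int_E\Phi\ge\frac{h\tau}{16}-\KK h^2,\qquad\int_E|\Phi(Z)-\Phi(Z')|\,dZ\le\KK h^2 .
\]
For a suitable $h=K^{-O(1)}$ we obtain $\int_E\min\{\Phi(Z),\Phi(Z')\}\,dZ\ge h\tau/32$. Choose $\eps$ so that $4\eps\|Z\|\le h$ on the support of $\Phi$. Then the parts of $E$ and its reflection inside this support lie in $\mathcal G$. The event in \eqref{eq:unique} is invariant under positive scaling, so \eqref{eq:lift} and $q\le p$ complete the proof.
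\end{proof}

\section{A Fully Polynomial Time Algorithm for Random Networks}\label{sec:pred}

We first record a bound for smoothed distributions. Let $p$ be the density of $\D'=\D_0*\cN(0,\sigma^2I)$, and let $r=\sigma\zeta/(3d)$ for a small $\zeta>0$. Within distance $\sigma d/\zeta$ of its center, a Gaussian density decreases by at most a factor $e^2$ under a shift of length $3r$. Therefore, for every set $S$,
\begin{equation}\label{eq:erode}
\int_Sp_{3r}\ge e^{-2}\big(\D'(S)-e^{-1/\zeta}\big).
\end{equation}

\begin{lemma}\label{lem:visible}
In the setting of Theorem \ref{thm:pred}, let $\zeta\le\gamma/d$ and let $d$ be large. There are $r,\tau\ge\zeta^{O(1)}$ such that each neuron, with probability $1-O(\zeta)$, is either $(r,\tau)$-visible or has $\D$-mass $O(\zeta)$ on one side of its hyperplane.
\end{lemma}
\begin{proof}
Let $S=\{x:|\ip wx+b|\le r\}$.

(a) Take for $p$ the density, set to zero on the boundary of its support. We use the following facts about isotropic log-concave densities \cite{LV}. First, $p(u)\ge e^{-O(d)}\sup p$ for $\|u\|\le1/9$. Second, a one dimensional marginal has density at most $1$, and density $\Omega(\zeta)$ at any point with mass at least $\zeta/2$ on each side.

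Let $r$ be a small constant times $\zeta^2/d$, and let $\lambda=27r$. For $\|u\|\le1/9$, log-concavity gives
\[
p((1-\lambda)x+\lambda u)\ge p(x)^{1-\lambda}p(u)^\lambda\ge e^{-O(\lambda d)}p(x).
\]
So $p_{3r}((1-\lambda)x)=\Omega(p(x))$, and $\int_Sp_{3r}=\Omega(\Pr[(1-\lambda)x\in S])$. Suppose that both sides of the hyperplane have mass at least $\zeta$. Then $|b|\le\zeta^{-1/2}$. The last event asks that $\ip wx$ lie in an interval of length at least $2r$, within $O(r\zeta^{-1/2})$ of $-b$. Its probability is therefore $\Omega(r\zeta)$.

(b) For $\|x\|\le\sqrt d$ we have $\Pr_w[|\ip wx|>t]\le2e^{-t^2/2}$. Choose $t=O(\sqrt{\log(1/\zeta)})$ so that this bound equals $\zeta^2$. With probability $1-2\zeta$ over $w$, both $\D_0$ and $\D_1$ give mass at most $\zeta$ to $\{|\ip wx|>t\}$. If $|b|>(1+\sigma_0)t$, then one side of the hyperplane has mass $O(\zeta)$. Otherwise the smoothed component gives $S$ mass $\Omega(r)e^{-O(t^2)}\ge r\zeta^{O(1)}$. Apply \eqref{eq:erode} to this component and multiply by $\gamma$.

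(c) Divide $[-d/\zeta,d/\zeta]$ into intervals of length $r$. Under the law of $\ip wx$, the intervals of mass below $r\zeta^2/d$ have total mass $O(\zeta)$, and so does the complement of this range. Since $-b$ is drawn from the same law, $\D(S)\ge r\zeta^2/d$ with probability $1-O(\zeta)$. Apply \eqref{eq:erode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pred}]
Take $R=\poly(d)$ and $m=\lceil3c\rceil+1$. With probability $1-2k^2e^{-d^{1/3}/2}$, all $|\ip{w_i}{w_j}|$ with $i\ne j$ are at most $d^{-1/3}$. The Gram matrix of the $w_i^{\otimes m}$ is then within $d^{-1/3}$ of the identity in operator norm. Since $w_i^{\otimes m}/(1+b_i^2)^{m/2}$ is a subtensor of $v_i^{\otimes m}$, the network is $(m,2(2R)^m)$-conditioned.

Let $\zeta=(\gamma\eps/d)^C$ for a large constant $C$, and take $r$ and $\tau\le\zeta$ from Lemma \ref{lem:visible}. Apply Theorem \ref{thm:main} with $\pi$ uniform, with accuracy $\zeta$ and with $\delta=\zeta$. All directions lie in $W$ with probability $1-k\zeta$.

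A neuron missing from the output has $|a_i|<\zeta$, or agrees with an affine function outside a set of mass $O(\zeta)$. In all three cases $\E\|x\|^4\le\poly(d)$. By Cauchy--Schwarz, $F$ is within $\poly(d)\zeta^{1/4}$ in $L^2(\D)$ of a linear combination of the coordinates of $\xb$ and the functions $|\ip{\hat v}\xb|$, with coefficients of norm $\poly(d)$.

Run least squares over such combinations, with this norm constraint, on fresh examples. By Chebyshev's inequality, $\poly(d/\eps)$ examples estimate the linear and quadratic terms of the loss well enough to give error at most $\eps$. Finally, $|t|=2f(t)-t$, and an affine function takes two units.
\end{proof}

\section{Hardness for Nearly Gaussian Input}\label{sec:hard}

Notation in this section is local. Algorithms here are ordinary Boolean ones, which read real numbers to polynomially many bits. We call a quantity \emph{negligible} if it is $n^{-\omega(1)}$.

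\begin{assumption}\label{ass:lwe}
For every constant $c$ there are a modulus $n^c\le q\le\poly(n)$ and a distribution of integer errors $|e|\le n^2$ for which the following holds. Polynomial size circuits cannot distinguish polynomially many samples $(a,\ip sa+e\bmod q)$ from uniform samples with constant advantage. Here $s$ is uniform in $\{\pm1\}^n$, and each $a$ is uniform in $\mathbb Z_q^n$.
\end{assumption}

By \cite{Mic}, this follows from the hardness of standard LWE with polynomial modulus against polynomial size circuits.

\subsection{The Network}

Let $\Delta:\R\to[-1,1]$ be the triangle wave of period $1/n$,
\[
\Delta(t)=\frac8{\pi^2}\sum_{j\ge1\text{ odd}}\frac{\cos(2\pi jnt)}{j^2}.
\]
Put $A=1/(8n)$, $T=\lceil\log n\rceil$ and $\zeta=n^{-12}$. The function $A\Delta$ has slopes $\pm1/2$. On $[-T,T]$ it equals a sum $\sum_{i\le k}a_i'f(t-b_i')$ with $k=\Theta(nT)$, $|a_i'|\le1$ and $|b_i'|\le T+1$.

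Let $d=n+k$ and write $x=(x',u)\in\R^n\times\R^k$. For $s\in\{\pm1\}^n$ set $t=\ip s{x'}/\sqrt n$ and
\[
F_s(x)=\Gamma(t,u):=\sum_ia_i'f(t+\zeta u_i-b_i').
\]
The directions are $(s/\sqrt n,\zeta e_i)/\sqrt{1+\zeta^2}$, and their least singular value is at least $\zeta/2$. This proves part 2 of Theorem \ref{thm:hard}.

\subsection{The Distribution}

We work with real functions of the form $E(t)=\int e^{i\omega t}d\mu(\omega)$, where $\mu$ is a finite complex measure, and set $\|E\|_*=|\mu|(\R)$. This norm is complete and submultiplicative, and it dominates the supremum norm. Note that $\|\Delta\|_*=1$.

Let $\Pi$ be the contraction that restricts $\mu$ to $|\omega|<\pi n$. If $E$ has period $1/n$ and $g=\Pi g$, then
\begin{equation}\label{eq:beat}
\Pi(Eg)=(\text{mean of }E\text{ over a period})\cdot g,
\end{equation}
because each nonzero frequency of $E$ moves the spectrum of $g$ outside $(-\pi n,\pi n)$.

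Let $\chi:\R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[-T,T]$ and to $0$ outside $[-T-1,T+1]$. For $\|u\|_\infty\le n$ define
\[
H_u(t)=\chi(t)\,\frac{\Gamma(t,u)-\Gamma(t,0)}A,\qquad G_u=\Delta+H_u .
\]
Thus $F_s=AG_u(t)$ whenever $|t|\le T$. We have $|H_u|\le8n^2k\zeta$ and $|H_u'|\le9nk$. Carlson's inequality $\|H\|_*^2\le\|H\|_{L^2}\|H'\|_{L^2}$ then gives $\|H_u\|_*\le n^{-3}$ for large $n$.

Let $J=\lfloor\sqrt{\log n}\rfloor$. Let $L_0=1,L_1,\dots,L_J$ be the Legendre polynomials, orthonormal for the uniform distribution on $[-1,1]$. Legendre corrections were used to match moments in \cite{DKS}. Here their coefficients are slowly varying functions.

\begin{lemma}\label{lem:rho}
For $\|u\|_\infty\le n$ there is $\rho_u$ with $\|\rho_u-1\|_*\le n^{-3+o(1)}$, $\Pi\rho_u=1$, and $\Pi(L_i(G_u)\rho_u)=0$ for $1\le i\le J$.
\end{lemma}
\begin{proof}
We seek $\rho=1+\sum_{j=1}^JL_j(\Delta)g_j$ with $g_j=\Pi g_j$. Over a period, $\Delta$ is uniformly distributed on $[-1,1]$. So \eqref{eq:beat} gives $\Pi\rho=1$ and $\Pi(L_i(\Delta)\rho)=g_i$. The remaining conditions become
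\[
g_i=-\Pi\Big[\big(L_i(G_u)-L_i(\Delta)\big)\Big(1+\sum_jL_j(\Delta)g_j\Big)\Big],\qquad1\le i\le J .
\]
The coefficients of $L_i$ are at most $2^{O(J)}=n^{o(1)}$. Hence $\|L_j(\Delta)\|_*\le n^{o(1)}$ and $\|L_i(G_u)-L_i(\Delta)\|_*\le n^{-3+o(1)}$. The right side is therefore a contraction in the norm $\max_j\|g_j\|_*$, and its fixed point has norm at most $n^{-3+o(1)}$.
\end{proof}

Set $\rho_u=1$ for all other $u$. To sample from $\D_s$, draw $u\sim\cN(0,I_k)$, and then draw $x'$ with density proportional to $\rho_u(t)$ relative to $\cN(0,I_n)$. Since $\rho_u-1$ has only frequencies $|\omega|\ge\pi n$, the normalizing constant is $1\pm e^{-\Omega(n^2)}$. This proves part 1 of Theorem \ref{thm:hard}. By \eqref{eq:erode}, the neurons with $|b_i|\le1$ are visible with $r,\tau=1/\poly(d)$.

\subsection{The Reduction}

Let $\mathcal Y$ be the law of $Az+\cN(0,1)$, with $z$ uniform in $[-1,1]$.

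\begin{lemma}\label{lem:mixture}
Up to negligible total variation distance, an example from $(\D_s,F_s)$ can be generated as follows. Draw $u\sim\cN(0,I_k)$ and $y\sim\mathcal Y$ independently. Draw $\theta\in\{0,1\}$, $\omega\ge\pi n$ and a phase $\phi$, from a law that depends on $(u,y)$ but not on $s$. Then draw $x'$ with density proportional to $1+\theta\cos(\omega t+\phi)$ relative to $\cN(0,I_n)$.
\end{lemma}
\begin{proof}
Both distributions put negligible mass outside the region $|t|,|y|\le T$, $\|u\|_\infty\le n$, so we work inside it. Relative to $\cN(0,I_{d+1})$, a true example has density
\[
\rho_u(t)\exp\big(yAG_u(t)-A^2G_u(t)^2/2\big),
\]
up to negligible error.

Let $E_y$ be the degree $J$ Taylor polynomial of $z\mapsto\exp(yAz-A^2z^2/2)$. This function is bounded by $e^2$ on the complex disc $|z|\le1/(AT)$, so its $j$-th coefficient is at most $e^2(AT)^j$. Since $\|G_u\|_*\le2$ and $J\to\infty$, the density is negligibly close to $\Psi=\rho_uE_y(G_u)$. Moreover $\|\Psi-1\|_*=o(1)$.

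Expand $E_y$ in Legendre polynomials. Lemma \ref{lem:rho} shows that $\Pi\Psi$ is the constant $c(y)=\frac12\int_{-1}^1E_y$. Up to negligible error, $c(y)$ is the density of $\mathcal Y$ relative to $\cN(0,1)$. The real function $\Psi/c(y)-1$ has norm $o(1)$ and only frequencies $|\omega|\ge\pi n$. It is therefore an average of functions $\theta\cos(\omega t+\phi)$ as in the statement. Each $1+\theta\cos(\omega t+\phi)$ has Gaussian mean $1\pm e^{-\Omega(n^2)}$, so normalizing has a negligible effect.
\end{proof}

The spectral mass of $\Delta$ and of $H_u$ beyond frequency $\Omega$ is at most $\poly(n)/\sqrt\Omega$. The function $\Psi$ is a polynomial of degree $O(J)$ in these two functions and the $g_j$. So we may also assume $\omega\le2^n$, and polynomially many bits of precision suffice below.

\begin{proof}[Proof of Theorem \ref{thm:hard}]
It remains to prove part 3. Given $(u,y,\theta,\omega,\phi)$, we carry out the last step of Lemma \ref{lem:mixture} using a sample $(a,b)\in\mathbb Z_q^n\times\mathbb Z_q$.

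Let $a'=(a+U)/q$ with $U$ uniform in $[0,1)^n$, so that $a'$ is uniform on the torus. Let $\sigma=\omega/(2\pi\sqrt n)\ge\sqrt n/2$. Draw $x''$ from $\cN(0,\sigma^2I_n)$ conditioned on $x''\equiv a'\pmod1$, and set $x'=x''/\sigma$. A Gaussian of this width is exponentially close to uniform modulo $1$, so $x'$ is exponentially close to $\cN(0,I_n)$. Accept $x'$ with probability
\[
\tfrac12\big(1+\theta\cos(2\pi b/q+\phi)\big),
\]
and otherwise repeat with a new sample.

For LWE samples,
\[
\omega t=2\pi\ip s{x''}\equiv2\pi\ip s{a'}\equiv2\pi b/q+O(n^2/q)\pmod{2\pi}.
\]
So $((x',u),y)$ is within $O(n^2/q)$ of a true example in total variation. We choose $q$ so that the total error over all the examples we need is $o(1)$. For uniform samples, acceptance is independent of $x'$. We then obtain, up to negligible error, a Gaussian $x$ and an independent label of mean zero.

Run the supposed algorithm on these examples. A vector within $1/d$ of some $\pm w_i$ reveals $\pm s$ through the signs of its first $n$ coordinates, and this can be checked on further LWE samples. If instead the algorithm returns $h$, clip it to $[-A,A]$, which does not increase its error where $|t|\le T$. We have $\E F_s^2\ge A^2/4$, and $|t|>T$ contributes negligibly. So a successful $h$ satisfies $\E[h(x)y]\ge A^2/5$, whereas for uniform samples this correlation is negligible. Polynomially many further examples tell the two cases apart.

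In either case we distinguish with constant advantage. The tuples $(u,y,\theta,\omega,\phi)$ are independent of $s$ and of the samples, so by averaging we may fix them as advice. This contradicts Assumption \ref{ass:lwe}.
\end{proof}

\appendix
\section{Generalizing to Smooth Activation Functions}

The usual smooth activations have curvature almost everywhere, so no visibility condition is needed.

\begin{theorem}\label{thm:smooth}
Fix $c\ge1$, and replace $f$ by the logistic function, $\tanh$ or softplus. Let $k$, $|a_i|$ and $\mathrm{Var}(y\mid x)$ be at most $d^c$, let $|b_i|\le c\log d$, and let the directions be independent and uniform. Let $\D=\D_0*\cN(0,\sigma^2I)$, where $0<\sigma\le1$ and $\D_0$ is any distribution on the ball $\|x\|\le\sqrt d$. Then in time $\poly(d,1/\sigma,1/\eps)$ one can find, with probability $1-O(1/d)$, a network $\hat F$ with $\E_\D(\hat F-F)^2\le\eps$.
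\end{theorem}
\begin{proof}
Take $K=\poly(d/\sigma)$ and $m=\lceil3c\rceil+1$. In Section \ref{sec:alg}, replace $|\ip v\xb|$ by $f(\ip wx+b)$, replace $v^{\otimes\ell}$ by $w^{\otimes\ell}$, and omit $L_\alpha$. The new units are bounded by $O(R\|\xb\|)$ and are $O(\|\xb\|)$-Lipschitz in $(w,b)$. So the proof of Lemma \ref{lem:filter} goes through once we have a substitute for Lemma \ref{lem:ideal}.

Take $q$ from Lemma \ref{lem:q}, with $r$ a small constant times $\sigma/d$ and $\tau$ a small constant. By \eqref{eq:erode}, $\int q=\Omega(1)$. For $J\in[d+1]^{\ell+1}$ define $A_J$ by $A_J\,d\D=(-1)^\ell\nabla^\ell(\xb^Jq)\,dx$. Then $\|A_J\|\le\KK$, and integration by parts gives
\[
\E[A_J(x)f(\ip wx+b)]=c_J(w,b)\,w^{\otimes\ell},\qquad c_J(w,b)=\int\xb^Jq(x)f^{(\ell)}(\ip wx+b)\,dx .
\]
The function $f^{(\ell)}(t)$ is a nonzero polynomial of degree at most $\ell+1$ in the logistic function of $t$ or $2t$. It therefore has at most $\ell+1$ real zeros, counted with multiplicity. Let $\mathcal Z$ be the set of these zeros, and let $P$ be a polynomial with exactly the same zeros and multiplicities. For a suitable sign of $P$,
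\[
P(t)f^{(\ell)}(t)\ge\Omega\big(\min\{1,\mathrm{dist}(t,\mathcal Z)\}^{O(1)}e^{-O(|t|)}\big).
\]
Under $\D$, the variable $\ip wx$ has density at most $1/\sigma$. For all but a $d^{-c-1}$ fraction of $w$, it has magnitude $O(\sqrt{\log d})$ outside a set of mass $1/d$. Since $q\le p$, for these $w$ and all $|b|\le c\log d$ we obtain
\[
\int q(x)\,(Pf^{(\ell)})(\ip wx+b)\,dx\ge K^{-O(1)}.
\]
The left side is a combination of the $c_J(w,b)$ with coefficients at most $\KK$. Hence $\sum_Jc_J(w,b)^2\ge K^{-O(1)}$, which is the required substitute.

As in the proof of Theorem \ref{thm:main}, Lemma \ref{lem:decomp} now finds $\pm w_i$, to any inverse polynomial accuracy, for every neuron with $|a_i|$ above any inverse polynomial threshold. We finish with norm constrained least squares over the functions $f(\pm\ip{\hat w}x+b)$, with $b$ in a fine grid.
\end{proof}

\end{document}
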